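\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, bm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\V}[1]{\bm{#1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\title{A lower bound for the van der Waerden number \(w(3,k)\)\\ matching the densest progression-free sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The van der Waerden number \(w(3,k)\) is the smallest \(N\) for which \([N]\) cannot be split into a blue set with no three-term arithmetic progression and a red set with no \(k\)-term one. Following work of Green and Hunter, Cao recently showed that \(w(3,k)\ge k^{c\log k}\) for a small constant \(c>0\). We determine the optimal constant in terms of \(r_3(N)\), the largest size of a subset of \([N]\) with no three-term progression. Namely, we prove that \(w(3,k)>N\) as soon as \(k\ge \frac{N}{r_3(N)}\exp\bigl((\log N)^{6/13+o(1)}\bigr)\), whereas \(k>\frac{N}{2r_3(N)}\) is necessary. With the best known progression-free sets this gives \(w(3,k)\ge k^{0.1471\log_2 k}\) for large \(k\). It also shows that the bound \(w(3,k)\le k^{O(\log k)}\) suggested by Green is equivalent to \(r_3(N)\le N\exp(-\Omega(\sqrt{\log N}))\). The same argument yields \(w(5,k)\ge k^{(\log k)^{7/6-o(1)}}\).
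\end{abstract}

\section{Introduction}

We write \(k\)-AP for an arithmetic progression with \(k\) terms and nonzero common difference. Given \(\ell,k\ge3\), the number \(w(\ell,k)\) is the smallest \(N\) such that each red-blue coloring of \([N]=\{1,\ldots,N\}\) has a blue \(\ell\)-AP or a red \(k\)-AP. It exists by van der Waerden's theorem~\cite{vdW}. Our main concern is the case \(\ell=3\). Logarithms are natural unless a base is shown.

The early lower bounds of Brown, Landman and Robertson~\cite{BLR} and of Li and Shu~\cite{LiShu} had the form \(k^{2-o(1)}\). Green~\cite{Green} discovered that \(w(3,k)\) grows faster than every power of \(k\), and Hunter~\cite{Hunter} raised Green's bound to \(k^{\Omega(\log k/\log\log k)}\). The strongest result that we know of is due to Cao~\cite{Cao}, who proved that
\[
w(3,k)\ge k^{c\log k}
\]
for some \(c>0\) and all large \(k\). The constant is not optimized there, and the proof gives a value below \(10^{-8}\).

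Upper bounds come from density. Let \(r_\ell(N)\) be the largest size of an \(\ell\)-AP-free subset of \([N]\). A coloring of \([N]\) with no red \(k\)-AP has a blue point in each of \(\lfloor N/k\rfloor\) disjoint intervals of length \(k\). Therefore
\begin{equation}\label{eq:density}
w(\ell,k)\le N\qquad\text{whenever}\qquad k\le\frac{N}{2r_\ell(N)}.
\end{equation}
Raghavan's refinement~\cite{Raghavan} of the Kelley--Meka theorem~\cite{KM} gives \(w(3,k)\le\exp((\log k)^{6+o(1)})\) in this way. Read in the opposite direction, \eqref{eq:density} says that each lower bound for \(w(3,k)\) produces dense \(3\)-AP-free sets. The quality of such sets is usually measured by
\[
\gamma=\limsup_{N\to\infty}\frac{\log_2\bigl(N/r_3(N)\bigr)}{\sqrt{\log_2N}}.
\]
Behrend~\cite{Behrend} showed that \(\gamma\le2\sqrt2\). Elsholtz, Hunter, Proske and Sauermann~\cite{EHPS} obtained \(\gamma\le2\sqrt{\log_2(24/7)}\), and a recent preprint of Elsholtz and Roth~\cite[Theorem~1.2]{ER} gives \(\gamma<2.60685\).

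Green~\cite{Green} suggested that \(w(3,k)\le k^{O(\log k)}\). By \eqref{eq:density}, a lower bound \(w(3,k)\ge k^{c\log_2k}\) for all large \(k\) forces \(c\le\gamma^{-2}\). In particular, the exponent in Cao's theorem cannot be replaced by one of larger order unless \(\gamma=0\). We show that the limit set by \eqref{eq:density} is attained, whatever the value of \(\gamma\) may be.

\begin{theorem}\label{thm:main}
We have
\[
\liminf_{k\to\infty}\frac{\log_2w(3,k)}{(\log_2k)^2}=\frac1{\gamma^2},
\]
where the right-hand side is \(\infty\) if \(\gamma=0\). In particular, for every sufficiently large \(k\),
\[
w(3,k)\ge k^{0.1471\log_2k}.
\]
\end{theorem}

Only the numerical value depends on~\cite{ER}. Behrend's bound alone gives the constant \(\frac18-o(1)\), and the bound of~\cite{EHPS} gives \(0.1406\).

Theorem~\ref{thm:main} comes from an approximate converse to \eqref{eq:density}. It uses no structural information about the progression-free set, or about the sets that are forbidden in red. Put
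\[
\Delta(N)=(\log N)^{6/13}(\log\log N)^{4/13},
\]
and note that \(\Delta(N)=o(\sqrt{\log N})\).

\begin{theorem}\label{thm:transfer}
There are absolute constants \(K,N_0>0\) such that the following holds for all \(\ell\ge3\), all \(N\ge N_0\) and all integers
\[
k\ge\frac{N}{r_\ell(N)}\exp\bigl(K\Delta(N)\bigr).
\]
If \(\mathcal F\) is a family of at most \(N^2\) subsets of \([N]\), each of size at least \(k\), then some \(\ell\)-AP-free subset of \([N]\) meets every member of \(\mathcal F\). In particular, \(w(\ell,k)>N\).
\end{theorem}

We record two further consequences. In the first, the new implication is the one from \(w(3,k)\) to \(r_3(N)\). The second shows that the analogue of Green's suggested bound is false for \(\ell\ge5\).

\begin{corollary}\label{cor:further}
The following statements hold.
\begin{enumerate}
\item[\textup{(1)}] We have \(w(3,k)\le k^{O(\log k)}\) if and only if \(r_3(N)\le N\exp(-\Omega(\sqrt{\log N}))\).
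\item[\textup{(2)}] For some \(c>0\) and all large \(k\), we have \(w(5,k)\ge\exp\bigl(c(\log k)^{13/6}(\log\log k)^{-2/3}\bigr)\).
\end{enumerate}
\end{corollary}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:transfer}}

The blue set will have the form \(\bigcup_v(U_v\cap A_v)\). The sets \(U_v\) are separated, in the sense that a \(3\)-AP in their union lies in just one of them. The sets \(A_v\) are independent random affine copies of a largest progression-free set. Separated regions were used by Green~\cite{Green}, and the idea of making an independent random choice in each region is Hunter's~\cite{Hunter}.

In~\cite{Green,Hunter,Cao} the regions come from small balls or boxes in a torus of some dimension \(D\). They occupy a proportion \(\exp(-\Omega(D))\) of the torus, while Dirichlet's theorem supplies progressions of length \(N^{\Omega(1/D)}\) whose images barely move. This kind of separation therefore costs a factor \(\exp(\Omega(\sqrt{\log N}))\) in \(k\), which changes the constant we are after. Our task is to separate at cost \(\exp(o(\sqrt{\log N}))\).

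We use \(s\) independent random maps to a torus, each of which tests an integer against two separated regions. One region is tiny and the other has constant measure. A given large set of integers visits both regions even if \(\rho\) coordinates of the map are badly distributed on it, where \(\rho\) is a large parameter. An element of \(U_v\) should land in the tiny region for a sparse set \(S_v\) of tests, and in the large region for the rest. The total cost is then \(\exp(O(s))\), although \(\Omega(\rho s)\) coordinates are allowed to be bad.

The difficulty is that a small proportion of the tests may fail outright on a given progression, and the failed tests may cover some of the sets \(S_u\). We therefore excuse the elements of \(U_v\) from the tests in \(S_u\) whenever \(v\to u\) in an auxiliary digraph. Every small set of vertices has many common in-neighbors, so there are many \(v\) for which all the damaged sets are excused. The digraph has no short directed cycles, so among any three labels there is one whose tests bind all three. This keeps the sets \(U_v\) separated.

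\subsection{Notation and auxiliary lemmas}

Throughout this subsection \(\rho\) is a sufficiently large integer, and
\begin{equation}\label{eq:parameters}
b=\rho^2,\qquad h=\lceil\rho^2\log\rho\rceil,\qquad a=\lceil1500h^2\log\rho\rceil,\qquad s=ah,\qquad t=\rho^{14}.
\end{equation}
Thus \(s=\Theta(\rho^6(\log\rho)^4)\). Let \(\T=\R/\Z\), and let \(\mu\) be the uniform probability measure on \(\T^b\). For \(\V y\in\T^b\) we put \(\|\V y\|_1=\sum_{j=1}^b\|y_j\|_{\T}\), where \(\|\cdot\|_{\T}\) is the distance to the nearest integer. All distances in \(\T^b\) refer to \(\|\cdot\|_1\).

We twice use the following observation. Suppose that a random process has \(n\) steps, and that each step fails with conditional probability at most \(p\le1\), whatever happened earlier. Any prescribed \(j\) steps then all fail with probability at most \(p^j\). Hence, for real \(x\ge0\),
\begin{equation}\label{eq:sequential}
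\Prob(\text{at least \(x\) steps fail})\le2^np^x.
\end{equation}

We begin with the two regions. They are a variant of Ruzsa's niveau sets~\cite{Ruzsa}, adapted to the equation \(\V y_1+\V y_3=2\V y_2\). Let \(F(\V y)=\sum_{j=1}^b\sin(2\pi y_j)\). This function is odd, vanishes at \(\V0\), and satisfies
\begin{equation}\label{eq:lipschitz}
|F(\V y)-F(\V z)|\le7\|\V y-\V z\|_1.
\end{equation}
Define
\[
\Omega_0=\{\V y\in\T^b:F(\V y)>21\rho,\ F(2\V y)<-21\rho\},\qquad
\Omega_1=\{\V y\in\T^b:\|\V y\|_1\le\rho\}.
\]

\begin{lemma}\label{lem:regions}
There is an absolute constant \(c_0\in(0,\frac12)\) for which the following hold.
\begin{enumerate}
\item[\textup{(1)}] If \(\V y_i\in\Omega_{\sigma_i}\) with \(\sigma_i\in\{0,1\}\) for \(i=1,2,3\), and \(\V y_1+\V y_3=2\V y_2\), then \(\sigma_1=\sigma_2=\sigma_3\).
\item[\textup{(2)}] There is an open set \(\Omega^*\) with \(\mu(\Omega^*)\ge2c_0\) such that each point at distance at most \(\rho\) from a point of \(\Omega^*\) belongs to \(\Omega_0\).
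\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:regions}]
Up to exchanging \(\V y_1\) and \(\V y_3\), there are four nonconstant patterns \((\sigma_1,\sigma_2,\sigma_3)\). We apply \eqref{eq:lipschitz} to each.
\begin{itemize}
\item For \((1,1,0)\), we have \(\|\V y_3\|_1\le3\rho\), so \(F(\V y_3)\le21\rho\).
\item For \((1,0,1)\), we have \(\|2\V y_2\|_1\le2\rho\), so \(F(2\V y_2)\ge-14\rho\).
\item For \((0,1,0)\), we have \(\|\V y_1+\V y_3\|_1\le2\rho\), so \(F(\V y_1)+F(\V y_3)=F(\V y_1)-F(-\V y_3)\le14\rho\).
\item For \((1,0,0)\), we have \(\|\V y_3-2\V y_2\|_1\le\rho\), so \(F(\V y_3)-F(2\V y_2)\le7\rho\).
\end{itemize}
Each conclusion contradicts the definition of \(\Omega_0\), which proves (1).

For (2), take \(\Omega^*=\{\V y:F(\V y)>35\rho,\ F(2\V y)<-35\rho\}\). Moving \(\V y\) by at most \(\rho\) changes \(F(\V y)\) and \(F(2\V y)\) by at most \(14\rho\) each, so the required containment holds. If \(\V y\) is uniform, then the \(b=\rho^2\) vectors \((\sin2\pi y_j,\sin4\pi y_j)\) are independent and identically distributed, with mean zero and covariance matrix \(\frac12I\). By the central limit theorem, \(\rho^{-1}(F(\V y),F(2\V y))\) converges in distribution to a nondegenerate Gaussian vector as \(\rho\to\infty\). Hence \(\mu(\Omega^*)\) tends to a positive constant.
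\end{proof}

By a \emph{random affine map} we mean the map \(\varphi:\Z\to\T^b\) given by \(\varphi(x)=x\V\theta+\V\zeta\), where \(\V\theta\) and \(\V\zeta\) are independent and uniform in \(\T^b\). Put \(\delta_0=c_0\) and \(\delta_1=e^{-2h}\). The next lemma says that such a map sends a fair share of any large set to each region. The factor \(\rho\) in the exponent of the failure probability is the source of our gain.

\begin{lemma}\label{lem:one-map}
Let \(X\subseteq\Z\) be a finite set with \(|X|\ge e^s\), and let \(\varphi\) be a random affine map. With probability at least \(1-e^{-\rho s/2}\), we have
\[
|X\cap\varphi^{-1}(\Omega_\sigma)|\ge\delta_\sigma|X|\qquad\text{for both }\sigma\in\{0,1\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:one-map}]
Put \(q=2\rho\) and \(\varepsilon=\frac1{2b}\), so that \((1-\varepsilon)^b\ge\frac12\) and \(2q^b\le e^{2h}\). Partition \(\T\) into \(q\) half-open arcs of equal length. For \(J\subseteq[b]\), a \emph{\(J\)-cell} is a subset of \(\T^b\) obtained by prescribing one of these arcs for each coordinate in \(J\), and leaving the other coordinates free. Call \(J\) \emph{balanced} if every \(J\)-cell \(C\) satisfies
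\[
|X\cap\varphi^{-1}(C)|\ge\left(\frac{1-\varepsilon}{q}\right)^{|J|}|X|.
\]
This property depends only on the pairs \((\theta_j,\zeta_j)\) with \(j\in J\), and it implies that every \(J\)-cell satisfies
\begin{equation}\label{eq:cell}
|X\cap\varphi^{-1}(C)|\ge\tfrac12\mu(C)|X|\ge e^{-2h}|X|.
\end{equation}
Start with the balanced set \(J=\emptyset\). For \(j=1,\ldots,b\) in turn, reveal \((\theta_j,\zeta_j)\). If \(J\cup\{j\}\) is balanced, add \(j\) to \(J\). Otherwise leave \(J\) unchanged and say that step \(j\) fails.

Condition on everything revealed before step \(j\). Fix a \(J\)-cell \(C\) and put \(Y=X\cap\varphi^{-1}(C)\). This set is already determined, and \(|Y|\ge e^{s-2h}\) by \eqref{eq:cell}. For distinct integers \(x,x'\), the pair \((x\theta_j+\zeta_j,(x'-x)\theta_j)\) is uniform in \(\T^2\). The points \(x\theta_j+\zeta_j\) with \(x\in Y\) are thus uniform and pairwise independent. The number of them in a given arc has mean \(|Y|/q\) and variance at most \(|Y|/q\). By Chebyshev's inequality, it is below \((1-\varepsilon)|Y|/q\) with probability at most \(q/(\varepsilon^2|Y|)\). Step \(j\) can fail only if this happens for one of the at most \(q^b\) choices of a cell and an arc. Its conditional failure probability is therefore at most
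\[
q^b\cdot4b^2q\cdot e^{2h-s}\le e^{5h-s}.
\]
By \eqref{eq:sequential}, the probability that at least \(\rho\) steps fail is at most \(2^be^{\rho(5h-s)}\le e^{\rho(6h-s)}\le e^{-\rho s/2}\).

Suppose that fewer than \(\rho\) steps fail, and let \(J\) be the final balanced set. Every \(J\)-cell has diameter at most \(\frac bq+\frac\rho2=\rho\). The cell containing \(\V0\) therefore lies in \(\Omega_1\). By Lemma~\ref{lem:regions}(2), the cells that meet \(\Omega^*\) lie in \(\Omega_0\), and their total measure is at least \(2c_0\). Both assertions now follow from \eqref{eq:cell}.
\end{proof}

We turn to the digraph. A vertex \(v\) \emph{dominates} a set \(W\) of vertices if \(v\to u\) for all \(u\in W\). Anbalagan, Huang, Lovett, Norin, Vetta and Wu~\cite{AHLNVW} deduced from a theorem of Haight~\cite{Haight} that there are finite digraphs with no short directed cycles in which all small sets are dominated. We need control of the number of vertices, so we give a direct construction for the case at hand.

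\begin{lemma}\label{lem:digraph}
There is a digraph on a vertex set \(V\) with the following properties.
\begin{enumerate}
\item[\textup{(1)}] \(|V|\le e^{a/10}\).
\item[\textup{(2)}] There are no loops and no directed cycles of length \(2\) or \(3\).
\item[\textup{(3)}] Every set of at most \(3h\) vertices is dominated by at least \(t\) different vertices.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:digraph}]
Put \(m=3h\) and \(Q=m^3+m^2+t\). Let \(V\) consist of all triples \(v=(i_v,L_v,M_v)\) with \(i_v\in[Q]\) and \(L_v,M_v\subseteq[Q]\), where \(|L_v|\le m\) and \(|M_v|\le m^2\). Declare that \(v\to u\) exactly when
\[
i_u\in L_v,\qquad L_u\subseteq M_v,\qquad\text{and}\qquad i_v\notin L_u\cup M_u.
\]
The set \([Q]\) has at most \((Q+1)^j\) subsets of size at most \(j\). Since \(Q+1\le\rho^{15}\) and \(1+m+m^2\le10h^2\), we get \(|V|\le\rho^{150h^2}\le e^{a/10}\).

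If \(v\to u\) and \(u\to v\), where possibly \(u=v\), then the first arc gives \(i_u\in L_v\) and the second gives \(i_u\notin L_v\). If \(v\to u\to u'\to v\), then the first two arcs give \(i_{u'}\in L_u\subseteq M_v\) and the third gives \(i_{u'}\notin M_v\). Both are impossible, so (2) holds.

Finally, let \(W\subseteq V\) with \(|W|\le m\). The sets \(L=\{i_u:u\in W\}\) and \(M=\bigcup_{u\in W}L_u\) have sizes at most \(m\) and \(m^2\), respectively. The union of \(L_u\cup M_u\) over \(u\in W\) has at most \(m^2+m^3\) elements, so at least \(t\) elements \(i\in[Q]\) lie outside it. For each such \(i\), the vertex \((i,L,M)\) dominates \(W\).
\end{proof}

Fix this digraph. We next assign a set of tests to each vertex, so that a small set of failed tests can damage only a few vertices. This is the usual random construction of a sampler, or of a list-recoverable code.

\begin{lemma}\label{lem:code}
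There are \(a\)-element sets \(S_v\subseteq[s]\), indexed by \(v\in V\), with the following properties.
\begin{enumerate}
\item[\textup{(1)}] \(|S_u\cap S_v|<\frac a4\) whenever \(u\ne v\).
\item[\textup{(2)}] If \(T\subseteq[s]\) and \(|T|\le\frac s{100}\), then at most \(3h\) vertices \(u\) satisfy \(|S_u\cap T|\ge\frac a4\).
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Divide \([s]\) into \(a\) blocks of size \(h\). Form each \(S_v\) by taking one uniformly random element from each block, with all choices independent. Fix \(T\) with \(|T|\le\frac s{100}\), and let \(p_1,\ldots,p_a\) be its densities in the blocks. Then \(\sum_ip_i\le\frac a{100}\). As \(e^4-1<60\), Markov's inequality gives
\[
\Prob\left(|S_v\cap T|\ge\frac a4\right)\le e^{-a}\,\Ex\, e^{4|S_v\cap T|}=e^{-a}\prod_{i=1}^a\bigl(1+(e^4-1)p_i\bigr)\le e^{-2a/5}.
\]
Since \(a\le\frac s{100}\), we may condition on \(S_u\) and take \(T=S_u\). So (1) fails with probability at most \(|V|^2e^{-2a/5}\le e^{-a/5}\). Summing over all \(T\) and all sets of \(3h\) vertices, we see that (2) fails with probability at most
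\[
2^s\bigl(|V|e^{-2a/5}\bigr)^{3h}\le\bigl(2e^{-9/10}\bigr)^s.
\]
Both bounds tend to zero as \(\rho\to\infty\), so some choice has both properties.
\end{proof}

Fix such sets \(S_v\), and put \(\eta=(c_0e^{-2})^s\). We can now construct the separated family.

\begin{lemma}\label{lem:separation}
There is a random family \((U_v)_{v\in V}\) of subsets of \(\Z\) with the following properties.
\begin{enumerate}
\item[\textup{(1)}] In every outcome, if \(x_i\in U_{v_i}\) for \(i=1,2,3\) and \(x_1+x_3=2x_2\), then \(v_1=v_2=v_3\).
\item[\textup{(2)}] Let \(X\subseteq\Z\) be a fixed finite set with \(\eta|X|\ge e^s\). With probability at least \(1-\exp\bigl(-\frac{\rho s^2}{400}\bigr)\), at least \(t\) vertices \(v\) satisfy \(|X\cap U_v|\ge\eta|X|\).
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:separation}]
Let \(\varphi_1,\ldots,\varphi_s\) be independent random affine maps, and let \(\sigma_v:[s]\to\{0,1\}\) be the indicator function of \(S_v\). For \(x\in\Z\) and \(v\in V\), define the set of errors
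\[
E_v(x)=\{g\in[s]:\varphi_g(x)\notin\Omega_{\sigma_v(g)}\},
\]
and put
\[
U_v=\left\{x\in\Z:|E_v(x)\cap S_u|<\frac a4\ \text{ for every \(u\in V\) with }v\not\to u\right\}.
\]

\begin{claim}\label{claim:separated}
Property \textup{(1)} holds for every choice of \(\varphi_1,\ldots,\varphi_s\).
\end{claim}

\begin{poc}
Let \(x_i\) and \(v_i\) be as in (1), and suppose that the \(v_i\) are not all equal. By Lemma~\ref{lem:digraph}(2), the set \(\{v_1,v_2,v_3\}\) spans no loop or directed cycle. It therefore contains a vertex \(u\) with \(v_i\not\to u\) for \(i=1,2,3\). Let \(u'\ne u\) be another of its vertices. By the definition of \(U_{v_i}\) and Lemma~\ref{lem:code}(1), each of the four sets
\[
E_{v_1}(x_1),\qquad E_{v_2}(x_2),\qquad E_{v_3}(x_3),\qquad S_{u'}
\]
contains fewer than \(\frac a4\) elements of \(S_u\). Hence some \(g\in S_u\) lies in none of them. For this \(g\) we have \(\varphi_g(x_i)\in\Omega_{\sigma_{v_i}(g)}\) for \(i=1,2,3\), while \(\sigma_u(g)=1\) and \(\sigma_{u'}(g)=0\). Since \(\varphi_g(x_1)+\varphi_g(x_3)=2\varphi_g(x_2)\), this contradicts Lemma~\ref{lem:regions}(1).
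\end{poc}

\begin{claim}\label{claim:large}
Property \textup{(2)} holds.
\end{claim}

\begin{poc}
We reveal the maps one at a time, maintaining a set \(X_v\subseteq X\) for every \(v\in V\). Initially \(X_v=X\). At step \(g\), reveal \(\varphi_g\) and check whether
\[
|X_v\cap\varphi_g^{-1}(\Omega_{\sigma_v(g)})|\ge\delta_{\sigma_v(g)}|X_v|\qquad\text{for all }v\in V.
\]
If so, replace each \(X_v\) by \(X_v\cap\varphi_g^{-1}(\Omega_{\sigma_v(g)})\). If not, say that step \(g\) fails and leave all the sets unchanged. Since \(|S_v|=a\) and \(ah=s\), at all times we have
\begin{equation}\label{eq:invariant}
|X_v|\ge\delta_0^s\delta_1^a|X|=\eta|X|\ge e^s.
\end{equation}
The sets present before step \(g\) depend only on \(\varphi_1,\ldots,\varphi_{g-1}\). So Lemma~\ref{lem:one-map} applies to each of them, and step \(g\) fails with conditional probability at most \(|V|e^{-\rho s/2}\le e^{-\rho s/3}\). Let \(T\) be the set of failed steps. By \eqref{eq:sequential},
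\[
\Prob\left(|T|>\frac s{100}\right)\le2^s\exp\left(-\frac{\rho s^2}{300}\right)\le\exp\left(-\frac{\rho s^2}{400}\right).
\]

Assume that \(|T|\le\frac s{100}\), and let \(W=\{u\in V:|S_u\cap T|\ge\frac a4\}\). Lemma~\ref{lem:code}(2) gives \(|W|\le3h\), so at least \(t\) vertices dominate \(W\) by Lemma~\ref{lem:digraph}(3). Let \(v\) be one of them, and let \(x\) belong to the final set \(X_v\). By construction, \(E_v(x)\subseteq T\). If \(v\not\to u\), then \(u\notin W\), and so \(|E_v(x)\cap S_u|\le|T\cap S_u|<\frac a4\). Thus \(X_v\subseteq U_v\), and \eqref{eq:invariant} gives \(|X\cap U_v|\ge\eta|X|\).
\end{poc}

The lemma follows from Claims~\ref{claim:separated} and~\ref{claim:large}.
\end{proof}

Our last tool is a standard second moment estimate for a random affine copy of a progression-free set.

\begin{lemma}\label{lem:copy}
Let \(\ell\ge3\) and \(N\ge1\). There is a random \(\ell\)-AP-free set \(A\subseteq[N]\) such that every nonempty \(Y\subseteq[N]\) satisfies
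\[
\Prob(A\cap Y=\emptyset)\le\frac{4N}{r_\ell(N)|Y|}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:copy}]
Take an \(\ell\)-AP-free set \(A^*\subseteq[N]\) of size \(r_\ell(N)\), and a prime \(p\) with \(2N<p\le4N\). Choose a nonzero residue \(\lambda\) and a residue \(\nu\) modulo \(p\), uniformly and independently. Let \(A\) be the set of \(x\in[N]\) for which \(\lambda x+\nu\) is congruent to an element of \(A^*\).

An \(\ell\)-AP in \(A\) would give distinct \(y_1,\ldots,y_\ell\in A^*\) with \(y_{i-1}-2y_i+y_{i+1}\equiv0\pmod p\) for \(1<i<\ell\). These second differences have absolute value less than \(p\), so they vanish, contrary to the choice of \(A^*\). Hence \(A\) is \(\ell\)-AP-free.

Each \(x\in[N]\) lies in \(A\) with probability \(\alpha=r_\ell(N)/p\). Two distinct elements of \([N]\) are sent to a uniformly random pair of distinct residues, so both lie in \(A\) with probability at most \(\alpha^2\). Thus \(|A\cap Y|\) has mean \(\alpha|Y|\) and variance at most \(\alpha|Y|\). Chebyshev's inequality gives \(\Prob(A\cap Y=\emptyset)\le1/(\alpha|Y|)\), as required.
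\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let \(N\) be large, and let \(\rho\ge2\) be the least integer for which the parameters in \eqref{eq:parameters} satisfy \(\rho s^2\ge1200\log N\). Then \(\rho\to\infty\) with \(N\). Since \(\rho s^2=\Theta(\rho^{13}(\log\rho)^8)\), minimality gives \(\rho s^2=\Theta(\log N)\) and \(\log\rho=\Theta(\log\log N)\). It follows that
\[
s^{13}=\Theta\bigl(\rho^{78}(\log\rho)^{52}\bigr)=\Theta\bigl((\rho s^2)^6(\log\rho)^4\bigr)=\Theta\bigl(\Delta(N)^{13}\bigr).
\]
Also \(t=\rho^{14}\ge\rho s^2\ge3\log N\) when \(N\) is large. As \(e^s/\eta=(e^3/c_0)^s\), we can choose the absolute constant \(K\) so that \(\exp(K\Delta(N))\ge e^s/\eta\). Every \(X\in\mathcal F\) then satisfies
\begin{equation}\label{eq:size}
\eta|X|\ge\frac{N}{r_\ell(N)}\,e^s\ge e^s.
\end{equation}

Take \((U_v)_{v\in V}\) from Lemma~\ref{lem:separation}. Let \(A_v\), for \(v\in V\), be copies of the random set in Lemma~\ref{lem:copy}, independent of one another and of the family \((U_v)\). Put
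\[
B=\bigcup_{v\in V}(U_v\cap A_v)\subseteq[N].
\]

\begin{claim}\label{claim:no-blue}
In every outcome, \(B\) is \(\ell\)-AP-free.
\end{claim}

\begin{poc}
Let \(x_1,\ldots,x_\ell\) be an \(\ell\)-AP in \(B\), and choose \(v_i\) with \(x_i\in U_{v_i}\cap A_{v_i}\). Applying Lemma~\ref{lem:separation}(1) to each three consecutive terms gives \(v_1=\cdots=v_\ell\). The progression then lies in \(A_{v_1}\), which is impossible.
\end{poc}

\begin{claim}\label{claim:no-red}
With positive probability, \(B\) meets every member of \(\mathcal F\).
\end{claim}

\begin{poc}
Fix \(X\in\mathcal F\). By \eqref{eq:size} and Lemma~\ref{lem:separation}(2), outside an event of probability at most \(\exp(-\rho s^2/400)\le N^{-3}\), there are \(t\) vertices \(v\) with \(|X\cap U_v|\ge\eta|X|\). Condition on such a family \((U_v)\). For each of these vertices, Lemma~\ref{lem:copy} and \eqref{eq:size} show that \(A_v\) misses \(X\cap U_v\) with probability at most \(4e^{-s}\le e^{-1}\). These \(t\) events are conditionally independent. Hence
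\[
\Prob(B\cap X=\emptyset)\le N^{-3}+e^{-t}\le2N^{-3}.
\]
The sum of these probabilities over \(X\in\mathcal F\) is at most \(2/N<1\).
\end{poc}

Claims~\ref{claim:no-blue} and~\ref{claim:no-red} prove the first assertion, and no lower bound imposed on \(N\) depends on \(\ell\). For the second assertion, let \(\mathcal F\) be the family of \(k\)-APs in \([N]\), which has at most \(N^2\) members. Coloring \(B\) blue and \([N]\setminus B\) red shows that \(w(\ell,k)>N\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix \(\beta>\gamma\), and put \(N=\lfloor2^{(\log_2k)^2/\beta^2}\rfloor\). Since \(\Delta(N)=o(\sqrt{\log N})\), for all large \(k\) we have
\[
\frac{N}{r_3(N)}\exp\bigl(K\Delta(N)\bigr)\le2^{\beta\sqrt{\log_2N}}\le k.
\]
Theorem~\ref{thm:transfer} gives \(w(3,k)\ge N+1>2^{(\log_2k)^2/\beta^2}\). Letting \(\beta\) decrease to \(\gamma\) shows that the lower limit is at least \(\gamma^{-2}\).

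For the reverse inequality we may assume that \(\gamma>0\). Fix \(0<\beta<\gamma\). For infinitely many \(N\), the integer \(k=\lceil2^{\beta\sqrt{\log_2N}}\rceil\) is at most \(N/(2r_3(N))\). For these \(N\), \eqref{eq:density} gives \(w(3,k)\le N\le2^{(\log_2k)^2/\beta^2}\). Letting \(\beta\) increase to \(\gamma\) proves the equality.

The numerical bound follows from \(\gamma<2.60685\), because \(2.60685^{-2}>0.1471\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:further}]
Suppose that \(r_3(N)\le N\exp(-c\sqrt{\log N})\) for some \(c>0\) and all large \(N\). Taking \(N=\lceil\exp(c^{-2}(\log2k)^2)\rceil\) in \eqref{eq:density} gives \(w(3,k)\le k^{O(\log k)}\). Conversely, suppose that \(w(3,k)\le\exp(C(\log k)^2)\) for some \(C>0\) and all large \(k\). Given a large \(N\), put \(k=\bigl\lceil\frac{N}{r_3(N)}\exp(K\Delta(N))\bigr\rceil\). Theorem~\ref{thm:transfer} gives \(N<w(3,k)\), so \(\log k\ge\sqrt{(\log N)/C}\). Therefore
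\[
\log\frac{N}{r_3(N)}\ge\log k-K\Delta(N)-\log2\ge\bigl(C^{-1/2}-o(1)\bigr)\sqrt{\log N},
\]
which proves (1).

For (2) we use Rankin's bound \(r_5(N)\ge N\exp(-O((\log N)^{1/3}))\); see~\cite{Rankin,OBryant}. Since \(\frac13<\frac6{13}\), Theorem~\ref{thm:transfer} provides an absolute constant \(K'\) such that \(w(5,k)>N\) whenever \(N\) is large and \(\log k\ge K'\Delta(N)\). Let
\[
N=\left\lfloor\exp\bigl(c(\log k)^{13/6}(\log\log k)^{-2/3}\bigr)\right\rfloor.
\]
For large \(k\) we have \(\log\log N\le3\log\log k\), and hence \(\Delta(N)\le3^{4/13}c^{6/13}\log k\). A sufficiently small \(c>0\) therefore gives \(w(5,k)\ge N+1\), which proves (2).
\end{proof}

\end{document}
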